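# Proof of Dynamical Localization in the Coherently Perturbed Quantum Standard Map at Arbitrary Kick Strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantum standard map (SM) whose kicks are modulated by $M\ge1$ incommensurate frequencies. The finiteness of its localization length has been inferred from simulations, experiments and mean-field theory. We prove that for every kick strength and every $M$ there is a range of perturbation strengths in which, for almost all values of the other parameters, the spectrum is pure point and the mean square displacement stays bounded forever. The size of this range and the mean localization length are bounded polynomially in terms of the kick strength, the Diophantine constants and one finite time of the unperturbed motion. For perturbations that need not be weak, we prove that confinement up to one finite time implies localization for all times.

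## I. Introduction

Quantum interference stops the chaotic diffusion of the SM [1], an effect which is understood as Anderson localization in momentum space [2]. Modulating the kicks with $M$ further frequencies leads to a lattice problem in $M+1$ dimensions [3,4]. Cold-atom experiments have shown a localization-delocalization transition for $M=2$ [5] and an exponentially enhanced localization length for $M=1$ [6].

Yamada, Matsui and Ikeda [7] studied the case $M=1$ numerically. For the localization length at perturbation strength $\epsilon$ they found
$$p_\xi\propto\kappa^2\exp(\mathrm{const}\cdot\epsilon\kappa^2),\qquad \kappa=K/\hbar, \tag{1}$$
in a "quantum regime" $\epsilon\lesssim\hbar^2$. They explained Eq. (1) by the self-consistent theory with a hypothesis on the cut-off length. The case $M\ge2$ was studied in the same way in Ref. [8], and by field theory in Ref. [9]. None of these methods proves that $p_\xi$ is finite.

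The published rigorous results known to us do not prove it either. Bourgain established localization of the unperturbed SM for small $\kappa$ [10]; see also Ref. [11]. Shi and Wen [12] and Jian, Shi and Yan [13] recently reached arbitrary coupling, but for undriven nearest-neighbor models. For driven random chains, localization is known under periodic driving in a perturbative regime [14] and under quasi-periodic driving that decays in space [15]. The recent theorem on the two-dimensional Anderson model [16] needs independent potentials at all sites.

This paper has two aims. The first is to prove that the perturbed SM has a localized phase at every kick strength and for every $M$. The second is to give a finite-time criterion for localization that holds beyond weak perturbation.

Several ideas are borrowed. We use Jensen's formula as Herman did [17], and a complex quasi-momentum in the spirit of Refs. [18,19]. The induction on scales descends from Fröhlich and Spencer [20], and chains of resonant sites were used by Bourgain [21]. Double resonances are removed by monotonicity, as in Refs. [12,13]. The alternative between localization and power-law spreading is modeled on Germinet and Klein [22].

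Section II introduces the model and Sect. III states the results. The localized phase is established in Sect. IV, and the finite-time criterion in Sect. V. Section VI discusses what remains open. Three elementary estimates are proved in the appendices.

## II. Models

Let $\hat n=-i\partial_q$, so that the momentum is $\hbar n$. The evolution at step $s$ is
$$U(s,\varphi)=e^{-i(\hbar\hat n^2/2+y\hat n)}\,e^{-i\kappa[1+\epsilon g(\varphi+s\omega)]\cos q},\qquad g(\phi)=\frac1M\sum_{i=1}^M\cos\phi_i .$$
Here $\omega,\varphi\in\mathbb T^M$, $\mathbb T=\mathbb R/2\pi\mathbb Z$, $|\epsilon|\le1$, and $y\in\mathbb T$ represents the quasi-momentum. The model of Ref. [7] is $M=1$, $y=0$. Starting it at momentum $n_0$ amounts to taking $y=\hbar n_0$.

For $\Psi_t=U(t-1,\varphi)\cdots U(0,\varphi)|0\rangle$ we define the mean square displacement (MSD) and the localization length by
$$m_2(t)=\sum_n n^2|\langle n|\Psi_t\rangle|^2,\qquad p_\xi^2=\sup_{t,\varphi}m_2(t).$$
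This $p_\xi^2$ is an upper bound for the saturated MSD.

The autonomous representation acts on sites $u=(n,j)\in\mathbb Z^d$, where $d=M+1$ and $j$ is conjugate to $\phi$:
$$\mathcal U_y=e^{-i\vartheta(\hat u)}e^{-i\kappa[1+\epsilon g(\phi)]\cos q},\qquad \vartheta(u)=\hbar n^2/2+yn+\omega\cdot j .$$
We write $|u|$ for the maximum norm and $B_\ell(u)$ for its balls. Put $Q(u,u_0)=\sup_t|\langle u|\mathcal U^t|u_0\rangle|$. Since $\langle n|\Psi_t\rangle=\sum_je^{ij\cdot(\varphi+t\omega)}\langle n,j|\mathcal U^t|0\rangle$, the Schwarz inequality and $Q\le1$ give
$$p_\xi^2\le C\sum_u(1+|u|)^{d+2}Q(u,0). \tag{2}$$
Throughout, $C$ and $c$ are positive constants that depend only on $M$.

Shifting one angle by $\pm i$ in the Fourier integral gives
$$|\mathcal U(u,u')|\le\min\{1,e^{3\kappa-|u-u'|}\}. \tag{3}$$
Translation by $u_0=(n_0,j_0)$ acts as
$$\mathcal U_y\longmapsto e^{-i\vartheta(u_0)}\,\mathcal U_{y+\hbar n_0}. \tag{4}$$

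The unperturbed SM on $\ell^2(\mathbb Z)$ is $U_y=e^{-i(\hbar\hat n^2/2+y\hat n)}V$ with $V=e^{-i\kappa\cos q}$. Its MSD averaged over $y$ is denoted by $\overline m_2(t)$.

## III. Localization in the perturbed quantum SM

Let $\Gamma\ge2$. We call the parameters *$\Gamma$-regular* if $\kappa\le\Gamma$ and
$$\|k\hbar\|_{\mathbb T}\ge\frac1{\Gamma k^2},\qquad \|j\cdot\omega\|_{\mathbb T}\ge\frac1{\Gamma|j|^{d}}\qquad(k\ne0,\ j\ne0), \tag{5}$$
where $\|\cdot\|_{\mathbb T}$ is the distance to $2\pi\mathbb Z$. Almost every $(\hbar,\omega)$ satisfies Eq. (5) for some $\Gamma$. We call the parameters *$\Gamma$-admissible* if in addition
$$\overline m_2(t)\le v_*^2t^2\quad\text{for some }1\le t\le\Gamma,\qquad v_*=10^{-4}. \tag{6}$$

We consider two ensembles, each with Lebesgue measure and with $\epsilon$ fixed.

- **(a)** $K$ and $\hbar$ are fixed, and $(y,\omega)$ varies.
- **(b)** $\kappa$ and $y$ are fixed, and $(\hbar,\omega)\in[0,4\pi)\times\mathbb T^M$ varies. This includes $y=0$.

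**Theorem 1.** *Let $\kappa>0$ and $M\ge1$ be arbitrary.*

*(i) All $\Gamma'$-regular parameters are $\Gamma$-admissible, for some $\Gamma$ that depends only on $\Gamma'$.*

*(ii) Let $|\epsilon|\le\Gamma^{-C}$, and let $\Omega$ be the $\Gamma$-admissible part of either ensemble. Then*
$$\int_\Omega Q(u,u_0)\le e^{-|u|^c}\quad\text{for }|u|\ge\Gamma^C+10|u_0|,\qquad \int_\Omega p_\xi^2\le\Gamma^C. \tag{7}$$
*Almost everywhere in $\Omega$, the operator $\mathcal U$ has pure point spectrum and $p_\xi<\infty$.*

Thus the localized phase exists at every kick strength, including the classically chaotic range. The bounds are polynomial in $\Gamma$. If the usual diffusive estimate $\overline m_2(t)\lesssim\kappa^2t$ holds at a suitable time of order $\kappa^2$, then $\Gamma=O(\kappa^2)$ for fixed Diophantine constants. In that case Theorem 1 gives a polynomial window in $\epsilon$ and a polynomial mean localization length, in qualitative agreement with Ref. [7]. We neither prove nor use that estimate.

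**Theorem 2.** *There is $\sigma=\sigma(M)>0$ with the following property. Fix $K$, $\hbar$ and any $|\epsilon|\le1$. Consider those $\omega$ for which, for some $\Gamma$ and some integer $T\ge\Gamma^C$, the parameters are $\Gamma$-regular and*
$$\int\frac{dy}{2\pi}\sum_{|u|>T^\sigma}|\langle u|\mathcal U_y^t|0\rangle|^2<T^{-10}\qquad(0\le t\le T). \tag{8}$$
*For almost every such $\omega$ and almost every $y$, the spectrum is pure point and $p_\xi<\infty$.*

## IV. Theoretical derivation

### A. Absence of ballistic motion

**Lemma 1.** *$\overline m_2(t)/t^2\to0$ as $t\to\infty$, uniformly in $\hbar$ and in bounded $\kappa$.*

This proves Theorem 1(i).

*Proof.* Brackets denote the average over $y$. The idea is that a ballistic component would leave the half-line almost surely, and Jensen's formula forbids this.

*Asymptotic velocity.* Call a bounded family $A_y$ covariant if $A_{y+\hbar}(a,b)=A_y(a+1,b+1)$, and put $\|A\|_2^2=\langle\|A_y\delta_0\|^2\rangle$. If $A$ is covariant up to a scalar phase, as $U$ is, then $\|A^*\|_2=\|A\|_2$. Hence $A\mapsto U^*AU$ is an isometry on covariant families. Now
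$$I_t:=\frac{U^{-t}\hat nU^t-\hat n}{t}=\frac1t\sum_{s=0}^{t-1}U^{-s}(\kappa\sin q)U^s,\qquad\|I_t\|_2^2=\frac{\overline m_2(t)}{t^2}.$$
By the mean ergodic theorem, $I_t$ is Cauchy in $\|\cdot\|_2$. It is also bounded by $\kappa$. It therefore converges strongly on $L^2(\mathbb T;\ell^2)$ to a bounded, self-adjoint, covariant $I_\infty$.

Suppose $I_\infty\ne0$. The symmetry $(n,y)\to(-n,-y)$ reverses its sign, so $\Pi=1_{(v,\infty)}(I_\infty)$ is nonzero for some $v>0$. Put $\pi_0=\|\Pi\|_2^2>0$.

The operators $U^{-t}\hat nU^t/t=\hat n/t+I_t$ converge to $I_\infty$ on vectors of finite support in $n$. They thus converge in the strong resolvent sense, and bounded continuous functions of them converge strongly [23, Theorems VIII.20 and VIII.25]. Consequently
$$\langle\|1_{n\le vt/2}\,U^t\Pi\delta_0\|^2\rangle\to0 .$$
Let $P=1_{n<0}$, let $\chi$ be the indicator of $[-vt/2,-vt/4]$, and let $B=P\Pi\chi$. By covariance, uniformly for $a$ in this interval, both $(1-P)\Pi\delta_a$ and $PU^t\Pi\delta_a$ tend to zero in mean square. Hence
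$$\langle\|B\|_{HS}^2\rangle=\big(\pi_0v/4+o(1)\big)t,\qquad\langle\|PU^tB\|_{HS}^2\rangle=o(t). \tag{9}$$

*Jensen's formula.* Periodize $V$ on the ring $\{-N,\dots,N-1\}$, and call the resulting unitary operators $V_N$ and $U_N$. Let $P_N$ project onto $S_0=\{-N,\dots,-1\}$.

By the Cauchy-Binet formula, $\det(P_NU_N^tP_N)$ is a sum over sequences $S_1,\dots,S_t=S_0$ of $N$-element sets. Each term depends on $y$ only through $\exp(-iy\sum_s\sum_{n\in S_s}n)$. This double sum is smallest only when every $S_s=S_0$. The determinant is therefore a trigonometric polynomial in $y$ whose extreme coefficient has modulus $|\det P_NV_NP_N|^t$.

Up to exponentially small entries, $P_NV_NP_N$ is the Toeplitz matrix with symbol $e^{-i\kappa\cos q}$. By the strong Szegő theorem [24], its determinant tends to $e^{-\kappa^2/4}$. Put $R_N=(P_NU_N^tP_N)^*(P_NU_N^tP_N)$. Jensen's formula gives
$$\langle-\log\det R_N\rangle\le t\,(\kappa^2/2+o(1))\qquad(N\to\infty). \tag{10}$$

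We have $0\le R_N\le1$, and $-\log r\ge\log\Lambda-\Lambda r$ for every $\Lambda>0$. For the contraction $B_N=P_N\Pi\chi$ it follows that
$$-\log\det R_N\ge\mathrm{Tr}\,B_N^*(-\log R_N)B_N\ge\log\Lambda\,\|B_N\|_{HS}^2-\Lambda\|P_NU_N^tB_N\|_{HS}^2 .$$
Average over $y$ and let $N\to\infty$, using $U_N\to U$ strongly. Then divide by $t$ and let $t\to\infty$. Equations (9) and (10) yield $\kappa^2/2\ge(\pi_0v/4)\log\Lambda$ for every $\Lambda$, which is impossible. So $I_\infty=0$.

Finally, $\|I_t\|_2$ is continuous in $(\kappa,\hbar)$ and $4\pi$-periodic in $\hbar$. Also $\|I_{kt}\|_2\le\|I_t\|_2$ for integers $k\ge1$, and $\|I_{t+s}\|_2\le\|I_t\|_2+\kappa s/t$. Dini's theorem along $t=2^m$ then gives the uniformity. ∎

### B. Barriers in the unperturbed SM

Let the parameters be $\Gamma$-admissible. Put $N=\lceil\Gamma^{C_0}\rceil$ and $\ell_0=N^{71}$. Every inequality below that requires $N$ to be large holds once $C_0=C_0(M)$ is large enough.

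**Lemma 2.** *For every $y$ and $|z|=1$ there are intervals $I_+\subset[1,\ell_0]$ and $I_-\subset[-\ell_0,-1]$, each of $N$ sites, with the following property. Suppose that $|\psi(n)|\le e^{|n|/\ell_0}$ on $\mathbb Z$ and $|(1-\bar zU_y)\psi|\le\eta$ on $I_\pm$. Then*
$$|\psi(a)|\le6N^2\eta+e^{-\sqrt N}$$
*at every $a\in I_\pm$ whose distance from the complement of $I_\pm$ is at least $N/4$.*

*Proof.* Take $t$ from Eq. (6), and put
$$h=\frac{v_*}{15\Gamma^4},\qquad\mathcal E=4v_*Nh .$$
Let $\tilde U_y$ be obtained from $U_y$ by repeating periodically its diagonal phases on $0\le n<N$. We study $G=(1-e^{-ix}\tilde U_y)^{-1}$.

The Bloch matrix of $\tilde U$ is the $N\times N$ matrix
$$A(k)_{ab}=\sum_{n\equiv b\ (\mathrm{mod}\ N)}\tilde U(a,n)e^{-ik(a-n)}.$$
It is entire in $k$, it is unitary for real $k$, and $\|A(k)\|\le e^{\kappa\sinh|\mathrm{Im}\,k|}$. The shift $k\to k+2\pi/N$ conjugates it by a diagonal unitary matrix. Brackets now denote the average over $x$, $y$ and $\mathrm{Re}\,k$.

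*Step 1: dependence on $\mathrm{Im}\,k$.* Let $\tilde m_2(b)$ be the MSD of $\tilde U$ at time $t$, started at $b$. It is at most $(\kappa t)^2$. Both $U$ and $\tilde U$ obey $\|e^{|\hat n-b|}U^s\delta_b\|\le2e^{2\kappa s}$.

Suppose $b\in[0,N)$ is farther than $\sqrt N$ from both ends. Duhamel's formula gives $\|(\tilde U^t-U^t)\delta_b\|\le4te^{2\kappa t-\sqrt N}$, so the two MSDs differ by at most $16te^{4\kappa t-\sqrt N}$. By Parseval's identity and Eqs. (4) and (6),
$$\langle\|\partial_kA^t\|_{HS}^2\rangle=\sum_{b=0}^{N-1}\langle\tilde m_2(b)\rangle\le4Nv_*^2t^2 .$$
In trace norm, therefore, $\langle\|\partial_kA^t\|_1\rangle\le2Nv_*t$.

We have $\|A^t\|\le e^2$ on $|\mathrm{Im}\,k|\le\Gamma^{-2}$. By Cauchy's estimate, the first-order Taylor remainder over a distance $h$ has norm at most $15h^2\Gamma^4=v_*h$. Thus for real $k$ and $|s|\le h$,
$$\langle\|A^t(k+is)-A^t(k)\|_1\rangle\le3v_*Nth. \tag{11}$$

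*Step 2: determinants.* Let $\xi,\xi'$ be vectors with entries of modulus one, and put $A'=A(k+is)+N^{-2}\xi'\xi^*$. Replacing $A(k+is)$ by $A'$ changes the $t$-th power by at most $te^3/N\le1$ in trace norm. Jensen's formula and Weyl's inequality between eigenvalues $\lambda_a$ and singular values $s_a$ give
$$\int\frac{dx}{2\pi}\log|\det(1-e^{-ix}A')|=\sum_a\log^+|\lambda_a(A')|\le\frac1t\sum_a\log^+s_a(A'^t)\le\frac{\|A'^t-A^t(k)\|_1}{t}.$$
The last step uses the unitarity of $A^t(k)$. By Eq. (11), the average of the right side is at most $\mathcal E$.

Write $F=\det(1-e^{-ix}A)$, $\mathcal G=(1-e^{-ix}A)^{-1}$, and
$$\Phi=\log^+\big(N^{-2}\max_{a,b}|\mathcal G_{ab}|\big).$$
Then $\det(1-e^{-ix}A')=F\,(1-e^{-ix}N^{-2}\xi^*\mathcal G\xi')$. The last factor is affine in each $\bar\xi_a$ and each $\xi'_b$. Average over their phases one at a time by Jensen's formula. The mean logarithm of its modulus is then at least the logarithm of the modulus of any coefficient, and hence at least $\Phi$. So
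$$\langle\log|F|\rangle+\langle\Phi\rangle\le\mathcal E\qquad(|\mathrm{Im}\,k|\le h). \tag{12}$$
Both terms are nonnegative, and the first vanishes for real $k$.

*Step 3: decay for half of the phases.* Let $Z(x,y)$ be the number of zeros of $F$ with $0\le\mathrm{Re}\,k<2\pi$ and $|\mathrm{Im}\,k|\le h/2$. It is a multiple of $N$. Let $J(s)$ be the mean of $\log|F|$ on the line $\mathrm{Im}\,k=s$. Jensen's formula for an annulus gives
$$J(h)+J(-h)-2J(0)\ge Zh/2 .$$
By Eq. (12), $\langle Z\rangle\le16v_*N$. Hence $Z=0$ outside a fraction $16v_*$ of the points $(x,y)$.

Let $\Theta(x,y)$ be the mean of $\Phi$ over the same rectangle. By Eq. (12), $\Theta\le8\mathcal E$ outside a fraction $1/8$.

Suppose that $Z=0$ and $\Theta\le8\mathcal E$. Then $\Phi$ is nonnegative, subharmonic and $2\pi/N$-periodic in the strip. The sub-mean inequality on discs of radius $h/4$ gives $\Phi\le6\Theta\le Nh/50$ on $|\mathrm{Im}\,k|\le h/4$. So $|\mathcal G_{ab}|\le e^{Nh/32}$ there. Shifting the contour in the inverse Bloch transform gives
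$$|G(a,n)|\le e^{-h|a-n|/8}\qquad(|a-n|\ge N/4). \tag{13}$$

The spectrum of $\tilde U$ consists of at most $N$ arcs, and $Z=0$ means that $e^{ix}$ lies outside them. Discard the $x$ within $1/(2N)$ of an end of an arc, which is a further fraction below $1/6$. The remaining $x$ satisfy $\|G\|\le3N$. This bound and Eq. (13) therefore hold on a set $E$ that fills at least half of $\mathbb T^2$.

*Step 4: decay on a square.* Tile $\mathbb T^2$ by squares of side between $N^{-3}$ and $2N^{-3}$. One of them, $S$, is at least half filled by $E$. By the Neumann series, $G$ is analytic with $\|G\|\le6N$ for complex $(x,y)$ within $N^{-2}/50$ of a point of $E\cap S$.

We use the two-constants theorem [25] in the following form. Let $f$ be analytic with $|f|\le1$ in $|\zeta|<2$, and let $|f|\le\eta'\le1$ on a quarter of $[-1,1]$ in measure. Then $|f|\le\eta'^{\,\theta}$ on $[-1,1]$, with an absolute constant $\theta>0$.

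At least a quarter of the horizontal sections of $S$ are at least a quarter filled by $E$. Apply the theorem to $G(a,n)/6N$, first in $x$ and then in $y$. On all of $S$ we obtain
$$|G(a,n)|\le6Ne^{-h'|a-n|}\qquad(|a-n|\ge N/4),\qquad h'=\theta^2h/8. \tag{14}$$

*Step 5: placing the barriers.* Write $z=e^{ix}$. By Appendix C, any $N^{70}$ consecutive integers contain an $n_1$ with
$$(x+yn_1+\hbar n_1^2/2,\ y+\hbar n_1)\in S .$$
On $I=[n_1,n_1+N)$ the rows of $\bar zU_y$ coincide with those of a translate $\tilde W$ of the periodic operator belonging to this point of $S$. Choose one such interval on each side of the origin, and let $G=(1-\tilde W)^{-1}$.

By absolute convergence, $\psi(a)=\sum_nG(a,n)(\psi-\tilde W\psi)(n)$. The terms with $n\in I$ contribute at most $6N^2\eta$. For the others, use Eq. (14) and $|(\psi-\tilde W\psi)(n)|\le C\Gamma e^{|n|/\ell_0}$. They contribute at most $CN\Gamma h'^{-1}e^{-h'N/8}\le e^{-\sqrt N}$. ∎

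### C. Resonances on the lattice

In subsections C to E the parameters are only assumed to be $\Gamma$-regular, and $|\epsilon|\le1$ is arbitrary.

Fix $|z|=1$. A finite set is *$\delta$-resonant* if it supports a unit vector $\psi$ with $\|(\mathcal U-z)\psi\|\le\delta$. A site $u$ is *$(\ell,\delta)$-resonant* if $B_\ell(u)$ is $\delta$-resonant. Appendix A proves two counting bounds.

**(R1)** The values of $\arg z$ at which a set $B$ is $\delta$-resonant are covered by $14|B|^2$ intervals of length $8|B|\delta$.

**(R2)** Let $\mathcal U=e^{-isD_0}\mathcal U'$, where $D_0$ is real diagonal and $\mathcal U'$ does not depend on $s$. Suppose that $1\le D_0(u)-D_0(u')\le R$ for all $u\in B$, $u'\in B'$. Then the $s\in[0,4\pi]$ for which $B$ and $B'$ are $\delta$-resonant at some common $z$ are covered by $14(|B||B'|R)^2$ intervals of length $16|B||B'|\delta$.

**Lemma 3.** *There are integers $C_1\ge3$ and $C_2$, depending only on $M$, with the following property. Let $\ell\ge\Gamma$, $\delta\le\ell^{-C_2}$ and $w=8\ell^2$. For all $y$ and $z$, a chain of distinct $(\ell,\delta)$-resonant sites with steps of length at most $w$ has at most $\ell^{C_1}/4w$ sites.*

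*Proof.* Put
$$\nu=(2\ell+1)^d,\quad N_1=14\nu^2(4\ell+1),\quad W=N_1w,\quad N_2=N_1+784\,\nu^6W^2(2W+1)^d .$$
Choose $C_1$ so that $4N_2w\le\ell^{C_1}$. Then choose $C_2$ so that $16\nu^2\delta<\Gamma^{-1}\ell^{-dC_1}$. Suppose that a chain has $N_2+1$ sites. Its diameter is less than $\ell^{C_1}$.

By Eq. (4), the site $(n,j)$ is resonant at $z$ exactly when $(n,0)$ is resonant at $ze^{i\omega\cdot j}$. In a fixed column $n$, Eq. (5) shows that each interval of (R1) accounts for at most one site of the chain. So each column contains at most $14\nu^2$ of its sites.

A slab of $4\ell+1$ columns therefore contains at most $N_1$ sites of the chain. Hence each site $u=(n,j)$ of the chain, except the last $N_1$, is followed by a resonant site $u+b$ with $|b|\le W$ and with $n$-component $|b_0|>2\ell$.

By Eq. (4), this means that $y+\hbar n\in S_b$. Here $S_b$ is the set of quasi-momenta for which $0$ and $b$ are resonant at a common $z$. Apply (R2) with $s=y$, $D_0=\hat n$ and $R=2W$. It covers $S_b$ by $56\nu^4W^2$ intervals of length $16\nu^2\delta$. By Eq. (5), each interval accounts for at most one column of the chain.

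There are at most $(2W+1)^d$ vectors $b$. The chain thus has at most $N_1+14\nu^2\cdot56\nu^4W^2(2W+1)^d=N_2$ sites, a contradiction. ∎

### D. From one scale to all scales

A *solution* is a polynomially bounded function $\psi$ with $\mathcal U\psi=z\psi$ and $|z|=1$. A site $u$ with $\psi(u)\ne0$ is an *$\ell$-peak* of $\psi$ if
$$|\psi(u')|\le e^{|u'-u|/\ell}|\psi(u)|\quad\text{for all }u'.$$
If $\psi\not\equiv0$, then for any $u$ the function $u'\mapsto e^{-|u'-u|/\ell}|\psi(u')|$ attains its maximum at some $u^*$. By the triangle inequality $u^*$ is an $\ell$-peak, and
$$|\psi(u)|\le e^{-|u^*-u|/\ell}|\psi(u^*)|. \tag{15}$$

The statement to be propagated is the following.

**H$(\ell,\delta)$:** *for all $y$ and $z$, every $\ell$-peak of every solution is $(\ell,\delta)$-resonant.*

By Eq. (4), it suffices to check this for a peak at the origin with $\psi(0)=1$.

We also need a cutting estimate, proved in Appendix B. Let $|\psi(u)|\le e^{|u|/L}$ with $L\ge4$, let $X\subset B_L(0)$, and let $r\ge24\Gamma$. If $|\psi(u)|\le\eta$ whenever $B_r(u)$ meets both $X$ and its complement, then
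$$\|[\mathcal U,1_X]\psi\|\le CL^d(r^d\eta+e^{-r/2}). \tag{16}$$
The same bound holds for $U_y$ on $\mathbb Z$.

**Lemma 4.** *Let $\ell\ge\max(\Gamma,C)$. Then H$(\ell,\ell^{-C_2})$ implies H$(L,e^{-\ell/2})$ for $\ell^{C_1}\le L\le\ell^{C_1^2}$.*

*Proof.* Let $\psi$ have an $L$-peak at $0$, with $\psi(0)=1$. Let $\mathcal C$ consist of $0$ and of all $(\ell,\ell^{-C_2})$-resonant sites that can be reached from $0$ through such sites by steps of length at most $w=8\ell^2$. By Lemma 3, $\mathcal C\subset B_{L/4}(0)$. Put
$$X=\{u:\mathrm{dist}(u,\mathcal C)\le w/2\}\subset B_L(0),\qquad r=w/4 .$$

Suppose $B_r(u)$ meets both $X$ and its complement. Then $w/4<\mathrm{dist}(u,\mathcal C)\le3w/4$. So $|u|\le L$, and $u$ is farther than $w/4$ from every resonant site. By hypothesis, the peak $u^*$ in Eq. (15) lies at a distance $\rho>w/4$ from $u$. Therefore
$$|\psi(u)|\le e^{-\rho/\ell}e^{(|u|+\rho)/L}\le e^{1-\ell}.$$
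Equation (16) now gives $\|(\mathcal U-z)1_X\psi\|=\|[\mathcal U,1_X]\psi\|\le e^{-\ell/2}$. Since $\|1_X\psi\|\ge1$, the origin is $(L,e^{-\ell/2})$-resonant. ∎

For large $\ell$ we have $e^{-\ell/2}\le\ell^{-C_1C_2}$, so the lemma can be iterated along $\ell_{k+1}=\ell_k^{C_1}$. Thus H$(\ell_0,\ell_0^{-C_2})$ at a single scale $\ell_0\ge\max(\Gamma,C)$ implies
$$\mathrm H(\ell,\delta_\ell)\quad\text{for all }\ell\ge\ell_0^{C_1},\qquad\delta_\ell=\exp\big(-\tfrac12\ell^{1/C_1^2}\big). \tag{17}$$
No parameters beyond those violating Eq. (5) have been excluded so far.

### E. Saturation of the MSD

**Proposition 5.** *Let $\ell_0\ge\max(\Gamma,C)$. In either ensemble, let $\Omega$ be a measurable set of $\Gamma$-regular parameters on which H$(\ell_0,\ell_0^{-C_2})$ holds. Then*
$$\int_\Omega Q(u,u_0)\le e^{-|u|^c}\quad\text{for }|u|\ge\ell_0^C+10|u_0|,\qquad\int_\Omega p_\xi^2\le\ell_0^C .$$
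*The spectrum is pure point almost everywhere in $\Omega$.*

*Proof.* Put $R=|u|$ and $\ell=\lceil\sqrt R\,\rceil$. Let $\mathcal D$ be the set of parameters for which $B_{R/4}(u)$ and $B_{R/4}(u_0)$ are $\delta_\ell$-resonant at a common $z$.

Some coordinate of $u$ has modulus $R$. On the first box that coordinate has constant sign and modulus at least $0.75R$. On the second box its modulus is at most $0.35R$. So (R2) applies, with the following choices.

- If the coordinate is $j_i$, take $s=\omega_i$ and $D_0=\hat j_i$.
- If it is $n$, in ensemble (a), take $s=y$ and $D_0=\hat n$.
- If it is $n$, in ensemble (b), take $s=\hbar$ and $D_0=\hat n^2/2$.

By Fubini's theorem, $\mathcal D$ has measure at most $R^C\delta_\ell$.

Now take parameters in $\Omega\setminus\mathcal D$. Let $\mathsf E$ be the spectral resolution of $\mathcal U$. Define the probability measure $\mu=\sum_a\rho_a\langle a|\mathsf E(\cdot)|a\rangle$, with weights $\rho_a\propto(1+|a|)^{-d-1}$. Let $P_z(a,b)$ be the density of $\langle a|\mathsf E(\cdot)|b\rangle$ with respect to $\mu$.

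For $\mu$-almost every $z$, the kernel $P_z$ is Hermitian and positive semidefinite, and $\sum_a\rho_aP_z(a,a)=1$. Hence $|P_z(a,b)|\le(\rho_a\rho_b)^{-1/2}$. By Eq. (3) and dominated convergence, each column of $P_z$ is a solution.

For each $z$, one of the two boxes is not resonant. Suppose it is the box around $u$. By Eq. (17), the solution $P_z(\cdot,u_0)$ has no $\ell$-peak in $B_{R/5}(u)$. Equation (15) then gives
$$|P_z(u,u_0)|\le C\sup_{\rho>R/5}(R+\rho)^{d+1}e^{-\rho/\ell}\le e^{-\sqrt R/10}.$$
In the other case the same bound follows from the column $P_z(\cdot,u)$.

Since $\langle u|\mathcal U^t|u_0\rangle=\int z^tP_z(u,u_0)\,d\mu$, we get $Q(u,u_0)\le e^{-\sqrt R/10}$ on $\Omega\setminus\mathcal D$. On $\mathcal D$ we use $Q\le1$. This proves the first bound, and Eq. (2) gives the second.

Finally, almost everywhere in $\Omega$ we have $\sum_uQ(u,u_0)^2<\infty$ for all $u_0$. The orbit of every basis vector is then precompact, so the spectrum is pure point by the RAGE theorem. ∎

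### F. Weak perturbation

To prove Theorem 1(ii), it remains to verify H$(\ell_0,\ell_0^{-C_2})$ at the scale $\ell_0=N^{71}$ of Lemma 2.

Let $\psi$ have an $\ell_0$-peak at $0$ with $\psi(0)=1$, and put $\psi_0(n)=\psi(n,0)$. Let $\mathcal U^0$ be the operator with $\epsilon=0$. It acts on the row $j=0$ as $U_y$, and $\|\mathcal U-\mathcal U^0\|\le\kappa|\epsilon|$. We have
$$f:=(1-\bar zU_y)\psi_0=\bar z\,\big[(\mathcal U-\mathcal U^0)\psi\big](\cdot,0).$$
Use the norm bound for jumps shorter than $N$, and Eq. (3) for the longer ones. This gives
$$|f(n)|\le\eta:=C\big(N^{d+1}|\epsilon|+e^{-N/2}\big)\qquad(|n|\le\ell_0).$$

By Lemma 2, $|\psi_0|\le6N^2\eta+e^{-\sqrt N}$ in the middle halves of $I_\pm$. Let $X$ be the interval joining their centers. Equation (16) with $r=N/8$ gives
$$\|(U_y-z)1_X\psi_0\|\le\|[U_y,1_X]\psi_0\|+\|1_Xf\|\le N^C\big(|\epsilon|+e^{-\sqrt N}\big).$$
The exponent $C$ here does not depend on $C_0$.

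Place $1_X\psi_0$, whose norm is at least one, on the row $j=0$ and normalize it. Replacing $\mathcal U^0$ by $\mathcal U$ adds at most $\kappa|\epsilon|$ to the error. The total is below $\ell_0^{-C_2}$ if $C_0$ is large and $|\epsilon|\le\Gamma^{-C}$ with $C$ large. Proposition 5 now gives Theorem 1(ii). ∎

## V. Diffusion characteristics

We now prove Theorem 2. Take $\sigma=1/(2C_2+2d)$, $\lambda=\lceil T^\sigma\rceil$ and $\ell=2\lambda$. By Proposition 5 and a countable union over integer $\Gamma$ and $T$, it suffices to derive H$(\ell,\ell^{-C_2})$ from Eq. (8).

Since $\|\hat n\,\mathcal U^s\delta_0\|\le2\kappa s$, we have $\|\partial_y\mathcal U^t\delta_0\|\le T^3$ for $t\le T$. Hence Eq. (8) implies
$$\|1_{|u|>\lambda}\,\mathcal U_y^t\delta_0\|\le T^{-2}\qquad\text{for all }y\text{ and }t\le T. \tag{18}$$
Indeed, a violation at one point would keep the norm above $T^{-2}/2$ on an interval of length $T^{-5}$. The average in Eq. (8) would then be at least $T^{-9}/8\pi$.

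Let $\psi$ have an $\ell$-peak at $0$, with $\psi(0)=1$. Put $Y=\bar z\,\mathcal U$ and
$$G=\sum_{t=0}^{T-1}\Big(1-\frac tT\Big)Y^t\delta_0,\qquad f=\delta_0-(1-Y)G=\frac1T\sum_{t=1}^TY^t\delta_0 .$$
Then $\|(1-Y)f\|\le2/T$.

Let $G'=1_{B_\lambda(0)}G$ and $f'=\delta_0-(1-Y)G'$. By Eq. (18), $\|f'-f\|\le2/T$, so $\|(1-Y)f'\|\le6/T$. Because $G'$ has finite support and $Y^*\psi=\psi$, we have $\langle f',\psi\rangle=1$.

By Eq. (3), $\sum_{|u|>\ell}|f'(u)|e^{|u|/\ell}\le1/T$. Hence $f''=1_{B_\ell(0)}f'$ satisfies
$$\|(1-Y)f''\|\le8/T,\qquad|\langle f'',\psi\rangle|\ge\tfrac12 .$$
Since $|\psi|\le e$ on $B_\ell(0)$, the second inequality gives $\|f''\|\ge c\,\ell^{-d/2}$. The origin is therefore $(\ell,\delta)$-resonant with $\delta=C\ell^{d/2}/T\le\ell^{-C_2}$. ∎

Theorem 2 has two consequences. First, Eq. (8) involves finitely many continuous functions of $(\kappa,\epsilon)$, so it survives small changes of these parameters.

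Second, fix $K$, $\epsilon$ and a Diophantine $\hbar$. For almost every $\omega$, either the motion is localized for almost every $y$, or Eq. (8) fails for all large $T$. In the latter case, for every $p>0$,
$$\max_{t\le T}\int\frac{dy}{2\pi}\sum_u|u|^p|\langle u|\mathcal U^t|0\rangle|^2\ge T^{\sigma p-10}.$$
So a packet that is not localized spreads on the lattice $(n,j)$ at least as a power of time, as measured by its high moments. Unbounded but merely logarithmic spreading of all moments is excluded.

## VI. Concluding remarks

We have proved that the coherently perturbed SM has a localized phase at every kick strength and for any number of frequencies. For $M=1$ and weak perturbation this establishes the finiteness of the localization length, on which Eq. (1) rests, without a mean-field approximation or a cut-off hypothesis. For $M\ge2$ it shows that the critical perturbation strength is positive.

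Several questions remain open.

- We have not proved the exponential law (1) itself, nor localization for $M=1$ at all $\epsilon$.
- Lemma 1 gives no rate, so the dependence of $\Gamma$ on $\kappa$ is not explicit.
- The decay in Eq. (7) is only stretched exponential.
- The Anderson map of Ref. [7] is not covered. A random potential has arbitrarily long stretches without barriers, so the initial estimate cannot hold uniformly in position.

## Appendix A: Counting resonances

Let $Y$ be unitary and $D$ self-adjoint. Let $\mathcal F$ be a $D$-invariant subspace of dimension $\nu$ on which $1\le D\le R$. Let $S$ be the set of $s\in[0,4\pi]$ such that $\|(Y-e^{isD})\psi_s\|\le\delta$ for some unit vector $\psi_s\in\mathcal F$. We claim that $S$ is covered by $14\nu^2R^2$ intervals of length $8\nu\delta$.

Let $s,s'\in S$ and $\tau=s-s'\ne0$. Unitarity of $Y$ gives $|\langle\psi_{s'},(e^{i\tau D}-1)\psi_s\rangle|\le2\delta$. By Taylor's formula,
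$$|\langle\psi_{s'},D\psi_s\rangle|\le\frac{2\delta}{|\tau|}+\frac{|\tau|R^2}2 .$$
The right side is less than $1/\nu$ if $4\nu\delta\le|\tau|<1/(\nu R^2)$.

Suppose a half-open interval of length $1/(\nu R^2)$ contained $\nu+1$ points of $S$ at mutual distances at least $4\nu\delta$. Their Gram matrix $\langle\psi_{s'},D\psi_s\rangle$ would be strictly diagonally dominant, and hence of rank $\nu+1$. This is impossible. So the part of $S$ in such an interval is covered by $\nu$ intervals of length $8\nu\delta$. Since $14\nu R^2$ such intervals cover $[0,4\pi]$, the claim follows.

For (R1), take $Y=\mathcal U$, $D=1$ and $\mathcal F=\ell^2(B)$.

For (R2), let $\psi$ and $\psi'$ be the two resonant vectors. Then $\|(\mathcal U\otimes\overline{\mathcal U}-1)\,\psi\otimes\overline{\psi'}\|\le2\delta$. Apply the claim with $2\delta$ in place of $\delta$, and with
$$Y=\mathcal U'\otimes\overline{\mathcal U'},\qquad D=D_0\otimes1-1\otimes D_0,\qquad\mathcal F=\ell^2(B)\otimes\ell^2(B').$$

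## Appendix B: The cutting estimate

The norm in Eq. (16) is at most the sum of $|\mathcal U(u,u')||\psi(u')|$ over the pairs with exactly one member in $X$.

There are at most $2|X|(2r+1)^d$ such pairs with $|u-u'|\le r$, and each contributes at most $\eta$.

For a pair at distance $\rho>r\ge24\Gamma$, Eq. (3) gives $|\mathcal U(u,u')|\le e^{-7\rho/8}$, while $|\psi(u')|\le e^{1+\rho/4}$. These pairs contribute at most $C|X|e^{-r/2}$ in total.

## Appendix C: Equidistribution of the phases

Consider the points $(x+yn+\hbar n^2/2,\ y+\hbar n)\in\mathbb T^2$ for $L\ge\Gamma$ consecutive values of $n$. Take a character $(k_1,k_2)\ne0$ with $|k_1|,|k_2|\le H=L^{1/8}$, and let $\Sigma$ be its mean over these points.

If $k_1=0$, the sum is geometric, and Eq. (5) gives $|\Sigma|\le\pi\Gamma H^2/L$.

If $k_1\ne0$, apply van der Corput's inequality with shifts $r\le L^{1/4}$. The shifted correlations are geometric sums with frequency $k_1r\hbar$. By Eq. (5),
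$$|\Sigma|^2\le CL^{-1/4}+C\Gamma H^2L^{-1/2}\le C\Gamma L^{-1/4}.$$

The Erdős-Turán-Koksma inequality [26] then bounds the discrepancy by $C\Gamma^{1/2}L^{-1/9}$, uniformly in $x$, $y$ and the starting point. For $L=N^{70}$ this is smaller than the relative area of a square of side $N^{-3}$. Every such square is therefore visited.
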